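\documentclass[12pt,twoside]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rmrk}[theorem]{Remark}
\newenvironment{remark}{\begin{rmrk} \em}{\end{rmrk}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill {\small Q.E.D.} \par\medskip}
\newcommand{\proof}{\noindent \textsc{Proof.} }
\newcommand{\article}[3]{\textsc{{#1}}, {\itshape {#2}}, {{#3}}.}

\begin{document}

\title{\textbf{Ergodic polynomial potential wells \\ in the plane}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  The standard examples of ergodic motion in a potential live on a
  torus, and their potentials are singular or pieced together from bump
  functions. In this paper we construct polynomials $V$ in two
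  variables, tending to $+\infty$ at infinity, such that the flow of
  $\frac12|p|^2+V(q)$ on a compact regular energy surface is ergodic
  with nonzero Lyapunov exponents. Every smooth potential well is a
  locally uniform limit of such polynomials. The proof uses an array of
  nearly flat lenses and a cone bundle that depends on the recent past
  of the orbit.
\end{abstract}

\section{Introduction}
\label{sec-intro}

A particle in a planar polynomial potential has been a basic model of
Hamiltonian chaos since the experiments of H\'enon and Heiles \cite{hh}.
It is natural to ask whether such a system can be ergodic on a compact
energy surface. Generic smooth Hamiltonians are not ergodic \cite{mm},
and the best known polynomial candidate, the potential $x^2y^2$, turned
out to have stable periodic orbits \cite{dr}. The question also matters
in semiclassical analysis, where ergodicity of an energy surface is the
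hypothesis of the quantum ergodicity theorem for $-h^2\Delta+V$
\cite{hmr}.

The positive results concern motion on closed surfaces. On the torus
there are the potentials with Coulomb singularities of Knauf \cite{kn}
and the smooth potentials of Donnay and Liverani \cite{dl}, which are
sums of compactly supported radial functions. For geodesic flows, Donnay
\cite{d} obtained ergodic spheres by means of \emph{focusing caps}.
Burns and Gerber \cite{bg} made these spheres real analytic, and Burns
and Donnay \cite{bd} and Donnay and Pugh \cite{dp} attached caps to
embedded surfaces. More recently, Bernoulli geodesic flows have been
built on all products of spheres \cite{bgr}, ergodic billiards in
strictly convex tables \cite{fh}, and metrics of positive Liouville
entropy near the round sphere \cite{lluz}. None of these works treats a
particle confined by a potential well. To our knowledge, no polynomial
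potential in the plane was known to be ergodic on a compact regular
energy surface.

There are two difficulties. The first is the curve where the particle
runs out of kinetic energy. Think of a beam issuing from a point in a
uniform gravitational field. If it is launched steeply it is refocused
before it falls back to its initial level, and if it is launched at a
shallow angle it is not. The two behaviors are joined by a continuous
family of orbits, and the usual cones cannot accommodate the whole
family. Similarly, softening the walls of a dispersing billiard may
create elliptic islands \cite{tr}. The second difficulty is that a
polynomial cannot be made flat here and rotationally symmetric there.
Approximating a smooth example introduces small errors, of both signs,
everywhere.

Weak focusing also arises in the work of Bussolari and Lenci \cite{bl} on billiards with
a nearly flat focusing boundary. They observe that weak focusing does no
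harm to a beam which is sufficiently divergent. Only some of the
trajectories need the long run of the defocusing mechanism, and this run
can be fitted into a bounded region. The cone is then chosen according
to what the trajectory has just done. We too let dispersion
outweigh weak focusing, here in an arbitrary potential well. We cover the well with a fine array of nearly
flat lenses, on whose scale the focusing due to the given potential is
negligible. Rays that miss the core of a lens are dispersed. Rays that
enter it are defocused by a run which is very long compared with the
core, yet fits in one cell of the array. Rays that graze it get their
long run by winding around it. A device of the same kind shields the
turning curve.

The cores of the lenses are caps in the sense of Donnay. The idea that
a cap survives perturbations which preserve its boundary geodesic, and
the vanishing of the curvature there, is due to Burns and Gerber
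\cite{bg}. What we add is the cap along the turning curve, the nearly
flat lenses, and an exact polynomial solution of the constraints. As a
result, the answer to each of the following questions is yes
(Theorem \ref{thm-main}):

\begin{enumerate}
\item Is there a confining polynomial potential in the plane whose flow
  is ergodic on a compact regular energy surface?

\item Can that flow have nonzero Lyapunov exponents almost everywhere,
  and hence positive metric entropy?

\item Can every smooth potential well be approximated, uniformly on
  compact sets, by polynomials with both properties at a prescribed
  regular energy?
\end{enumerate}

The result concerns one energy level and two degrees of freedom. We give
no bound on the degree of the polynomial and we do not address mixing.

\medskip

Section \ref{sec-prel} fixes the notation and states the ergodicity
criterion that we use. In Section \ref{sec-caps} we study beams passing
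through a cap and construct our two caps. In Section \ref{sec-hyp} we
insert them in a given well and prove hyperbolicity and ergodicity for a
class of perturbations of the resulting potential. In Section
\ref{sec-poly} we show that this class contains polynomials.

\section{Preliminaries}
\label{sec-prel}

Let $H(q,p)=\frac12|p|^2+V(q)$, with $q,p\in\R^2$. Adding a constant to
$V$, we take the energy of interest to be $0$. We call $V\in
C^\infty(\R^2)$ a \emph{well} if $0$ is a regular value of $V$ and the
\emph{Hill region} $\Omega:=\{V\le0\}$ is nonempty, compact and
connected. Then $\Sigma:=\{H=0\}$ is a closed connected $3$-manifold.
The Hamiltonian flow $\phi^t$ on $\Sigma$ has no fixed points and
preserves the Liouville measure, to which all ergodic notions refer.

Let $N$ be the quotient of $T\Sigma$ by the direction of the flow,
endowed with any continuous norm. A vector $\xi\in N$ will be called a
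\emph{beam}. The flow is \emph{hyperbolic} if the Lyapunov exponents of
$D\phi^t$ on $N$ are nonzero almost everywhere. In this case its metric
entropy is positive, by Pesin's formula.

It is convenient to work with $W:=-2V$, so that $|p|^2=W(q)$ on
$\Sigma$. By the Maupertuis principle, the orbits in $\{W>0\}$ are
reparametrized geodesics of the metric $g:=W|dq|^2$, whose curvature is
\begin{equation}
  \label{curv}
  K=-\frac{\Delta\log W}{2W}.
\end{equation}
A dot will denote the derivative with respect to the arclength $\ell$ of
$g$. Over $\{W>0\}$ a beam is the same as a perpendicular Jacobi field,
that is, a solution of $\ddot J=-KJ$. We set
\begin{equation}
  \label{defQ}
  Q(\xi):=J\dot J, \qquad\mbox{so that}\qquad \dot Q=\dot J^2-KJ^2 .
\end{equation}
The set $\{Q\ge0\}$ is the cone of divergent beams. The bundle $N$ and
the action of the flow on it are smooth on all of $\Sigma$, also over
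$\partial\Omega$, where $g$ degenerates.

Consider an orbit segment whose endpoints lie over $\{W>0\}$. We say
that $Q$ \emph{gains} on it if, for every nonzero beam, $Q$ is strictly
larger at the end than at the beginning. This means that a certain
quadratic form is positive definite, so it is an open condition. By
(\ref{defQ}), $Q$ gains on every segment along which $K<0$.

The next theorem is the criterion of Katok and Burns \cite{kb} for an
eventually uniform infinitesimal Lyapunov function, in the special case
that we need. The assertion on the exponents goes back to Wojtkowski
\cite{w}.

\begin{theorem}
  \label{thm-kb}
  Let $\phi^t$ be a smooth volume-preserving flow without fixed points
  on a closed $3$-manifold. Let $U$ be an open set and $Q$ a bounded
  continuous field of quadratic forms of signature $(1,1)$ on $N|_U$.
  Assume that:
  \begin{itemize}
  \item[(a)] $Q(D\phi^t\xi)\ge Q(\xi)$ whenever $t>0$, $\xi\in N_x$, and
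    $x,\phi^tx\in U$;
  \item[(b)] there is $c>0$ such that, for a.e.\ $x\in U$, there exist
    $t,t'>0$ with $\phi^tx,\phi^{-t'}x\in U$ and, for all $\xi\in N_x$,
    \[
      Q(D\phi^t\xi)\ge Q(\xi)+c|\xi|^2, \qquad
      Q(D\phi^{-t'}\xi)\le Q(\xi)-c|\xi|^2 .
    \]
  \end{itemize}
  If $\bigcup_t\phi^tU$ is connected, the restriction of the flow to
  this set is ergodic and hyperbolic.
\end{theorem}

\section{Geometrical optics and caps}
\label{sec-caps}

A simple closed curve $\Gamma\subset\{W>0\}$ is \emph{neutral} if it is
a geodesic of $g$, and $K=0$, $dK\ne0$ along it. Take Fermi coordinates
$(s,y)$ around $\Gamma$, with $y>0$ on the side where $K>0$. Then
$g=dy^2+G^2ds^2$, with $G=1$ and $G_y=0$ at $y=0$, and $G_{yy}=-KG$.
Also $K=k(s)y+O(y^2)$, with $k>0$. Therefore a geodesic near $\Gamma$
satisfies
\begin{equation}
  \label{geod}
  \ddot y=GG_y\,\dot s^2=-\tfrac12k(s)y^2(1+O(y))\,\dot s^2, \qquad
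  \dot y^2+G^2\dot s^2=1 .
\end{equation}

We first consider the rays that graze a neutral curve. No symmetry is
assumed here.

\begin{lemma}
  \label{lem-graze}
  Let $\Gamma$ be neutral for $W_1$ and let $\mathcal O$ be a
  neighborhood of $\Gamma$. There is $\alpha_0>0$ such that the
  following holds for every $W$ which is sufficiently $C^\infty$-close
  to $W_1$ on $\mathcal O$ and for which $\Gamma$ is neutral. If a
  geodesic crosses $\Gamma$ with $0<\dot y<\alpha_0$, then the crossing
  belongs to a segment in $\mathcal O$ on which $Q$ gains. This segment
  consists of an approach with $y<0<\dot y$, an excursion with $y>0$,
  and a departure with $y<0$, $\dot y<0$.
\end{lemma}

\proof It suffices to prove the claim, for large $n$, along any sequence
of functions $W_n\to W_1$ and of geodesics with $y(0)=0$ and
$\dot y(0)=\alpha_n\to0^+$. The corresponding functions $k_n$ converge
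uniformly to $k$, and the error terms in (\ref{geod}) are uniform in
$n$. Rescale by
\[
  \ell=\alpha_n^{-1/3}\tau, \qquad y=\alpha_n^{2/3}Y,
\]
and let a prime denote $d/d\tau$. As long as $\tau$, $Y$ and $Y'$ remain
bounded, we have $|\dot s|=1+O(\alpha_n^2)$ and
\[
  Y''=-\tfrac12k_n(s)Y^2+o(1), \qquad J''=-(k_n(s)Y+o(1))J .
\]
The coordinate $s$ runs around $\Gamma$ with speed
$\alpha_n^{-1/3}(1+o(1))$ in the variable $\tau$. Hence $k_n(s(\tau))$
converges weakly to the mean $\bar k>0$ of $k$. We write the equations
in integral form and use the Arzel\`a--Ascoli Theorem and uniqueness. It
follows that $Y$ and the fundamental solutions of the Jacobi equation
converge in $C^1$ to those of
\[
  Y''=-\tfrac12\bar kY^2, \quad Y(0)=0,\ Y'(0)=1, \qquad J''=-\bar kYJ,
\]
on every compact interval on which this system has a solution.

The limit $Y$ conserves $\frac12Y'^2+\frac16\bar kY^3$, so it returns to
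$0$ at a first time $\tau_1>0$, with $Y'(\tau_1)=-1$. Two solutions of
the limit Jacobi equation are $Y'$ and $\tau Y'+2Y$. Their data $(J,J')$
are, respectively, $(1,0)$ and $(0,3)$ at $\tau=0$, and $(-1,0)$ and
$(-\tau_1,-3)$ at $\tau=\tau_1$. So the excursion acts on $(J,J')$ by
the matrix
\[
  -\begin{pmatrix}1&\tau_1/3\\0&1\end{pmatrix},
\]
which does not decrease $JJ'$. Fix a small $\tau_0>0$. On $[-\tau_0,0)$
and on $(\tau_1,\tau_1+\tau_0]$ we have $Y<0$ and $Y'\ne0$, and there
$(JJ')'=J'^2+\bar k|Y|J^2$. Thus $JJ'$ gains on
$[-\tau_0,\tau_1+\tau_0]$. This property, and the description of the
three parts, persist for large $n$. Finally, $y\to0$ uniformly on the
segment, and $Q$ is a positive multiple of $JJ'$.
\qed

A \emph{cap} for $W$ consists of three compact sets $C\subset B\subset
B'$ in the plane. The boundaries of these sets must meet $\{W\ge0\}$ in
three disjoint smooth closed curves contained in $\{W>0\}$. We denote
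the first two curves by $\Gamma$ and $\partial B$, and require the
following.

\begin{itemize}
\item[(C1)] $\Gamma$ is neutral, and $C$ lies on the side $y\ge0$.

\item[(C2)] An orbit that crosses $\Gamma$ into $C$ does so in the
  course of a finite passage through $B$. This passage crosses
  $\partial B$, $\Gamma$, $\Gamma$, $\partial B$ transversally, in this
  order, and meets these curves at no other time. $Q$ gains on it.

\item[(C3)] The only orbits that stay over $B'$ for all $t\in\R$ are the
  two that run along $\Gamma$.
\end{itemize}

Our caps will be rotationally symmetric. Suppose that, on the part of
$B'$ where $W>0$, we have $g=dr^2+f(r)^2d\theta^2$. Suppose also that
$C$, $B$, $B'$ are bounded by level curves of $r$, and that $f'>0$
except on $\Gamma$, where $f=f_0$. The inner end $f=0$ may be either a
regular point or a component of $\partial\Omega$. The momentum
$L=f^2\dot\theta$ is conserved, and $\dot r=0$ only where $f=|L|$. If
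$|L|<f_0$, the orbit makes a passage as in (C2). If $|L|>f_0$, it turns
back outside $C$. If $|L|=f_0$, it either runs along $\Gamma$ or leaves
$B'$ in one time direction. So (C3) holds, and of (C2) only the gain
remains to be checked. For $|L|<f_0$ let $\Theta(L)$ be the increment of
$\theta$ (mod $2\pi$) over the passage through $B$.

\begin{lemma}
  \label{lem-twist}
  In the above situation, $Q$ gains on the passage if $\Theta'(L)>0$.
\end{lemma}

\proof Describe a beam at $\partial B$ by the variations
$(\delta\theta,\delta L)$. Since
$\nabla_{\partial_\theta}\partial_\theta=-ff'\partial_r$, varying the
identity $L=\langle\partial_\theta,\dot\gamma\rangle$ along $\partial B$
gives
\[
  Q=\delta\theta\,\delta L+ff'\dot r\,(\delta\theta)^2 .
\]
The passage preserves $\delta L$, reverses the sign of $\dot r$, and
gives $\delta\theta_{\rm out}=\delta\theta_{\rm in}+\Theta'\delta L$.
Hence
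\[
  Q_{\rm out}-Q_{\rm in}=\Theta'(\delta L)^2+ff'|\dot r|
  \left((\delta\theta_{\rm in})^2+(\delta\theta_{\rm out})^2\right),
\]
which is positive definite.
\qed

The first cap contains a component of $\partial\Omega$. Let $d>0$ and
let $\varphi$ be a holomorphic embedding into $\R^2=\mathbb C$ of the
cylinder $\{\theta+iz:\ \theta\in\R/2\pi\Z,\ |z|\le3d\}$. On its image
define
\begin{equation}
  \label{wall}
  W_d:=\frac{w(z)}{|\varphi'|^2}, \qquad
  w(z):=d\left(1-\frac{z^3}{d^3}\right).
\end{equation}

\begin{proposition}
  \label{prop-wall}
  The sets $\{0\le z\le2d\}$, $\{-d/4\le z\le2d\}$ and
  $\{-d/2\le z\le2d\}$ form a cap for $W_d$. Moreover $K<0$ for
  $-d\le z<0$.
\end{proposition}

\proof In the coordinates $(\theta,z)$ the Hamiltonian is
$(p_\theta^2+p_z^2-w)/(2|\varphi'|^2)$. So the flow on $\Sigma$ is a
smooth time change of that of $\frac12(p_\theta^2+p_z^2-w)$, also at the
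turning curve $z=d$. The metric is $w(z)(d\theta^2+dz^2)$. It has the
symmetric form above, with $f=\sqrt w$ and with $r$ increasing as $z$
decreases. With $Z=z/d$,
\[
  (\log w)''=-\frac{6Z+3Z^4}{d^2(1-Z^3)^2}.
\]
Thus $K$ has the sign of $z$ on $[-d,d)$, with a simple zero at $z=0$,
where also $w'=0$. This proves (C1) and the last assertion. For
$L=\lambda\sqrt d$, with $|\lambda|<1$,
\[
  \frac{\Theta}{2d}=\frac{\lambda}{(1-\lambda^2)^{1/6}}
  \int_0^1\frac{dZ}{\sqrt{1-Z^3}}
  +\int_{-1/4}^0\frac{\lambda\,dZ}{\sqrt{1-Z^3-\lambda^2}} .
\]
Both terms have positive derivative in $\lambda$, so Lemma
\ref{lem-twist} applies.
\qed

The second cap is a nearly flat lens. Let $\rho=|q|$.

\begin{proposition}
  \label{prop-lens}
  Let $0<\eps\le1/2$ and $M:=4/\eps$. There is a smooth radial function
  $\Psi\ge0$, vanishing for $\rho\ge16M$, such that:
  \begin{itemize}
  \item[(a)] $\sup\Psi\to0$ as $\eps\to0$;
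  \item[(b)] $e^{2\Psi}$ has a cap made of three discs centered at the
    origin and contained in $\{\rho<2M\}$;
  \item[(c)] $\Delta\Psi>0$ at all points of $\{\rho<16M\}$ outside the
    smallest of these discs.
  \end{itemize}
\end{proposition}

\proof We prescribe $\rho$ as a function of $f=\rho e^{\Psi}$. Set
\[
  \sigma(f):=1-\eps+\eps\,|1-f^2|^{-2/3}
  \qquad\mbox{for } 0\le f^2\le\tfrac32,\ f\ne1 .
\]
Extend $\sigma$ smoothly so that $\sigma'<0$ on $(1,16M)$ and $\sigma=1$
on $[16M,\infty)$. Then $\sigma\ge1$ everywhere, and $\sigma\le1+\eps$
for $f^2\ge3/2$. Define
\[
  \Psi:=\int_f^\infty(\sigma(\hat f)-1)\frac{d\hat f}{\hat f},
  \qquad \rho:=fe^{-\Psi},
  \qquad\mbox{so that}\qquad \frac{d\log\rho}{d\log f}=\sigma .
\]
We have $\Psi\le\mathrm{const}\cdot\eps+\eps\log(16M)$, which is
\emph{(a)}.

Near $f=0$, $\Psi$ is a smooth function of $f^2$, hence of $\rho^2$.
Near $f=1$ we use the variable $v=(f^2-1)^{1/3}$, in which
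\[
  \frac{d\log\rho}{dv}=\frac{3\left((1-\eps)v^2+\eps\right)}{2(1+v^3)}>0,
  \qquad \log f=\tfrac12\log(1+v^3).
\]
So $\Psi$ is smooth in the plane. Also, at $f=1$ the first two
derivatives of $\log f$ with respect to $\log\rho$ vanish, and the third
is positive. Since
\[
  \rho^2\Delta\Psi=\frac{d^2\log f}{(d\log\rho)^2}
  =\frac{d\,(1/\sigma)}{d\log\rho},
\]
we obtain \emph{(c)} and (C1) for $C:=\{f\le1\}$. Put $B:=\{f\le M\}$
and $B':=\{f\le2M\}$. These discs lie in $\{\rho<2M\}$.

It remains to estimate $\Theta'$. Write $\sigma=1-\eps+\eps\sigma_0$,
where $\sigma_0\ge1$. For $0<L<1$,
\[
  \frac{\Theta(L)}2=\int_L^M\frac{\sigma L\,df}{f\sqrt{f^2-L^2}}
  =(1-\eps)\arccos\frac LM+\eps I_1(L)+\eps I_2(L),
\]
where $I_1$ and $I_2$ are the integrals of
$\sigma_0L/(f\sqrt{f^2-L^2})$ over $[L,1]$ and $[1,M]$, respectively.
The substitution $f^{-2}-1=(L^{-2}-1)\cos^2\psi$ gives
\[
  I_1(L)=\int_0^{\pi/2}(1-f^2)^{-1/6}\,d\psi .
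\]
For fixed $\psi$, $f$ increases with $L$, so $I_1'\ge0$. Moreover
\[
  I_2'(L)=\int_1^M\frac{\sigma_0f\,df}{(f^2-L^2)^{3/2}}
  \ge\int_1^M\frac{df}{f^2}=1-\frac1M .
\]
Therefore
\[
  \frac{\Theta'(L)}2\ge\eps\left(1-\frac1M\right)-\frac1{\sqrt{M^2-1}}
  >\frac\eps2 .
\]
By symmetry the same bound holds for $-1<L<0$. At $L=0$ it holds in weak
form by continuity, because the passage depends smoothly on $L$. Lemma
\ref{lem-twist} completes the proof of \emph{(b)}.
\qed

The length $M\sim1/\eps$ is the run needed to defocus a lens of strength
$\eps$. It plays the role of the corridors of \cite{bl}.

\section{Hyperbolicity and ergodicity}
\label{sec-hyp}

In this section $V_0$ is a polynomial well that tends to $+\infty$ at
infinity. We put $W_0:=-2V_0$ and $\Omega_0:=\{W_0\ge0\}$, and fix $R$
with $\Omega_0\subset\{|q|<R\}$. We modify $W_0$ in two steps, choosing
three small parameters in the order $d$, $\eps$, $\delta$.

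Each component of $\partial\Omega_0$ is a real analytic closed curve.
For small $d$, a regular analytic parametrization of it extends to a
holomorphic embedding $\varphi$ as in (\ref{wall}). We orient it so that
$z>0$ outside $\Omega_0$, and take $d$ so small that these collars are
disjoint and contained in $\{|q|<R\}$. Using cutoff functions, let
$\tilde W$ be a pointwise convex combination of $W_0$ and $W_d$, which
equals $W_d$ for $-d\le z\le2d$ and equals $W_0$ outside the sets
$\{-2d<z<3d\}$. In the transition zones $W_0$ and $W_d$ have the same
sign. So $\tilde W$ vanishes precisely on the curves $z=d$, and it does
so regularly. Both $W_0$ and $W_d$ are $O(d)$ on the collars, whence
\begin{equation}
  \label{est1}
  \sup|\tilde W-W_0|=O(d).
\end{equation}

Next, let $q_1,\dots,q_m$ be the points of the lattice $\delta\Z^2$ that
lie in $\Omega_0\setminus\{z>-3d/4\}$. Let $\chi$ be a smooth function
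which equals $1$ for $|q|\le1/10$ and $0$ for $|q|\ge1/5$. With $\Psi$
as in Proposition \ref{prop-lens}, define $W_1$ on $\Omega_0$ by
\begin{equation}
  \label{defW1}
  \log\frac{W_1(q)}{\tilde W(q)}=\sum_{j=1}^m\left[
  2\Psi\!\left(\frac{20M(q-q_j)}\delta\right)
  +\chi\!\left(\frac{q-q_j}\delta\right)
  \log\frac{\tilde W(q_j)}{\tilde W(q)}\right],
\end{equation}
and put $W_1:=\tilde W$ elsewhere. The $j$-th term is supported in
$\{|q-q_j|\le4\delta/5\}$. For small $\delta$ these discs lie in
$\Omega_0$ and avoid $\{z\ge-d/2\}$, so $W_1$ is smooth and $-W_1/2$ is
a well.

On $\{|q-q_j|\le\delta/10\}$ the function $W_1$ is a constant multiple
of a rescaled copy of $e^{2\Psi}$. It therefore has a cap there.
Together with the caps of Proposition \ref{prop-wall}, we obtain
finitely many caps $C_i\subset B_i\subset B_i'$, with pairwise disjoint
$B_i'$. Let $\Gamma_i$ be their neutral curves, and set
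\[
  \Gamma:=\bigcup_i\Gamma_i, \qquad
  \Omega_*:=\Omega_0\setminus\bigcup_iC_i .
\]
Thus $\Gamma$ is the union of $\partial\Omega_0$ and of $m$ circles
centered at the $q_j$.

\begin{proposition}
  \label{prop-W1}
  For any $\eta>0$, the parameters can be chosen so that
  $\sup|W_1-W_0|<\eta$ and the curvature of $W_1|dq|^2$ is negative on
  $\Omega_*$.
\end{proposition}

\proof At most four terms of (\ref{defW1}) are nonzero at any point, so
the sum is bounded by $8\sup\Psi+O(\delta)$. In view of (\ref{est1}) and
Proposition \ref{prop-lens}\emph{(a)}, this gives the first assertion.

By (\ref{curv}), the second assertion says that $\Delta\log W_1>0$ on
$\Omega_*$. All the terms containing $\Psi$ have nonnegative Laplacian
there. Let $q\in\Omega_*$, and let $a$ be its distance from the nearest
$q_j$.
\begin{itemize}
\item If $a\le\delta/10$, we apply Proposition
  \ref{prop-lens}\emph{(c)}.

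\item If $\delta/10<a\le3\delta/4$, one lens contributes at least
  $c\,\delta^{-2}$, with $c>0$ independent of $\delta$. The term
  containing $\chi$ contributes $O(\delta^{-1})$ and $\log\tilde W$
  contributes $O(1)$. The total is positive for small $\delta$.

\item If $a>3\delta/4$, the lattice point nearest to $q$ is not one of
  the $q_j$. For small $\delta$ this forces $q\in\{-d<z<0\}$. There
  $\Delta\log\tilde W>0$ by Proposition \ref{prop-wall}, and the terms
  containing $\chi$ vanish.
\end{itemize}
\qed

We fix such a $W_1$ and call $W\in C^\infty(\R^2)$ \emph{compatible} if
$W<0$ for $|q|\ge R$ and each $\Gamma_i$ is a geodesic of $W|dq|^2$
along which $K=0$.

\begin{theorem}
  \label{thm-hyp}
  If $W$ is compatible and sufficiently $C^\infty$-close to $W_1$ on
  $\{|q|\le R\}$, then $V=-W/2$ is a well and its flow on $\Sigma$ is
  ergodic and hyperbolic.
\end{theorem}

\proof For $W$ close to $W_1$, $V$ is a well, and its Hill region is
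contained in the union of $\Omega_*$ and the $C_i$. The curves
$\Gamma_i$ remain neutral, since $dK\ne0$ is an open condition. We also
have $K<0$ on $\Omega_*$. Near $\Gamma$ this follows from
$K=k(s)y+O(y^2)$, which holds uniformly in $W$, and away from $\Gamma$
it follows from Proposition \ref{prop-W1} by compactness.

We claim that
\begin{equation}
  \label{mono}
  \begin{minipage}{0.82\linewidth}
    $Q$ does not decrease between any two points of an orbit that lie
    over the complement of $\bigcup_iB_i$.
  \end{minipage}
\end{equation}
Let $\alpha_0$ be given by Lemma \ref{lem-graze}, applied to each
$\Gamma_i$ with $\mathcal O$ in the interior of $B_i$. Consider the
segment between two such points. It is not tangent to any $\Gamma_i$,
because these curves are geodesics. So it makes finitely many visits to
the sets $C_i$, and each visit begins with a crossing at which
$\dot y>0$. We distinguish three cases.

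\begin{itemize}
\item[(I)] \underline{Visits with $\dot y\ge\alpha_0$}. The initial
  conditions on $\Gamma_i$ form a compact set, and the properties listed
  in (C2) are open. So they continue to hold for these orbits if $W$ is
  close to $W_1$. To such a visit we assign the whole passage through
  $B_i$. $Q$ gains on it.

\item[(II)] \underline{Visits with $\dot y<\alpha_0$}. To such a visit
  we assign the segment of Lemma \ref{lem-graze}. $Q$ gains on it.

\item[(III)] \underline{The remaining time}. The orbit is in $\Omega_*$,
  where $K<0$, and $Q$ does not decrease by (\ref{defQ}).
\end{itemize}

The segments assigned to different visits do not overlap. Indeed, a
segment of type (I) is a whole passage through $B_i$ containing one
visit only, and every other assigned segment that met it would be
contained in it. Two segments of type (II) could only overlap if the
departure of one met the approach of the other, but $\dot y$ has
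opposite signs on these. This proves (\ref{mono}). In terms of cones, we
use $\{Q\ge0\}$ in case (III), while in cases (I) and (II) we use the
image of this cone from the beginning of the assigned segment.

Now let $U$ be the set of points of $\Sigma$ lying over
$\Omega_*\setminus\bigcup_iB_i'$. Hypothesis \emph{(a)} of Theorem
\ref{thm-kb} follows from (\ref{mono}). An orbit starting in $U$ stays
outside $\bigcup_iB_i$ for a fixed length $\ell_0>0$, both forward and
backward, and there $K$ is bounded above by a negative constant. By
(\ref{defQ}), $Q$ changes along each of these two stretches by at least
$c|\xi|^2$, with $c>0$ uniform. Almost every such orbit returns to $U$
at arbitrarily large positive and negative times. So (\ref{mono}) yields
hypothesis \emph{(b)}.

Finally we show that (C3) holds for $W$. By (\ref{geod}), there is
$y_0>0$, independent of $W$, such that $y$ is concave along geodesics in
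the collar $\{|y|\le y_0\}$. If an orbit stays in this collar for all
times, $y$ is concave and bounded, hence constant, and (\ref{geod})
gives $y=0$. Suppose that (C3) fails for a sequence of compatible
$W_n\to W_1$. Then there are orbits that stay over some $B_i'$ for all
times and pass through a point outside the collar. A subsequence
converges to an orbit of $W_1$ that stays over $B_i'$ and is not
contained in $\Gamma_i$. This contradicts (C3) for $W_1$.

An orbit that never visits $U$ stays over a single $B_i'$. Therefore
$\bigcup_t\phi^tU$ is the complement in $\Sigma$ of finitely many closed
orbits. It is connected and has full measure, and Theorem \ref{thm-kb}
applies.
\qed

\section{Making the potential polynomial}
\label{sec-poly}

Theorem \ref{thm-hyp} imposes no symmetry on $W$, only two differential
equations along $\Gamma$. We have arranged for $\Gamma$ to be algebraic.
If $r_0$ is the common radius of the circles in $\Gamma$, then $\Gamma$
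is precisely the zero set of
\[
  P(q):=V_0(q)\prod_{j=1}^m\left(|q-q_j|^2-r_0^2\right).
\]
Moreover $P\to+\infty$ at infinity and $\nabla P\ne0$ on $\Gamma$.
Introduce the polynomials
\[
  A:=|\nabla P|^2, \qquad S:=A\,\Delta P-D^2P(\nabla P,\nabla P).
\]
Let $n=\nabla P/|\nabla P|$, so that $\mathrm{div}\,n=S/A^{3/2}$. For
$W>0$ near $\Gamma$, the components of $\Gamma$ are geodesics if and
only if $\mathrm{div}(\sqrt W\,n)=0$ on $\Gamma$. By this and
(\ref{curv}), the two equations are
\begin{align}
  A\,\nabla P\cdot\nabla W+2SW&=0 \quad\mbox{on }\Gamma, \label{eqG}\\
  W\Delta W-|\nabla W|^2&=0 \quad\mbox{on }\Gamma. \label{eqF}
\end{align}
Given the positive values of $W$ on $\Gamma$, they determine its first
and second normal derivatives there.

\begin{proposition}
  \label{prop-poly}
  There is a sequence of compatible polynomials that converges to $W_1$
  in $C^\infty(\{|q|\le R\})$. Each of them tends to $-\infty$ at
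  infinity.
\end{proposition}

\proof For a function of the form $W=a+bP+cP^2$, with $a$, $b$, $c$
smooth, (\ref{eqG}) and (\ref{eqF}) read, on $\Gamma$,
\begin{align}
  A^2b&=-A\,\nabla P\cdot\nabla a-2Sa, \label{eqb}\\
  a\left(2Ac+\Delta a+2\nabla b\cdot\nabla P+b\,\Delta P\right)
  &=|\nabla a+b\nabla P|^2 . \label{eqc}
\end{align}
We solve these identities in the whole plane, without introducing
denominators. Given a smooth function $u$, let
\[
  a:=A^6u^2, \qquad X:=6u\nabla A+2A\nabla u,
\]
so that $\nabla a=A^5uX$. Then (\ref{eqb}) holds with
\[
  b:=A^4u\,b_1, \qquad b_1:=-\nabla P\cdot X-2Su .
\]
Since $\nabla a+b\nabla P=A^4u\,(AX+b_1\nabla P)$, equation (\ref{eqc})
holds if
\[
  2Ac=A^2|AX+b_1\nabla P|^2-\Delta a-2\nabla b\cdot\nabla P-b\,\Delta P .
\]
After expanding the derivatives, each term on the right contains a
factor $A$. Cancelling it defines $c$ as a polynomial in $q$, $u$ and
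the derivatives of $u$ of order at most two. The operator
\[
  \mathcal Du:=a+bP+cP^2
\]
thus maps polynomials to polynomials, is continuous for the $C^\infty$
topology on compact sets, and always produces a solution of
(\ref{eqG})--(\ref{eqF}).

Choose $u_1\in C^\infty(\R^2)$ equal to $\sqrt{W_1}/A^3$ near $\Gamma$.
Then $W_1$ and $\mathcal Du_1$ agree on $\Gamma$, and both solve
(\ref{eqG})--(\ref{eqF}). So their difference vanishes on $\Gamma$
together with its first and second derivatives. As $\nabla P\ne0$ on
$\Gamma$, it follows that
\[
  W_1=\mathcal Du_1+P^3v_1 \qquad\mbox{for some } v_1\in C^\infty(\R^2).
\]
By the Weierstrass Theorem, approximate $u_1$ and $v_1$ in
$C^\infty(\{|q|\le3R\})$ by polynomials $u$ and $v$, and put
\[
  W:=\mathcal Du+P^3v-P^4\left(\frac{|q|^2}{4R^2}\right)^{\nu},
\]
where the integer $\nu$ is chosen last. Multiples of $P^3$ do not affect
(\ref{eqG})--(\ref{eqF}), so $W$ solves these equations. On
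$\{|q|\le R\}$ the last term tends to $0$ in $C^\infty$ as
$\nu\to\infty$. On $\{R\le|q|\le3R\}$ we have $W_1<0$, hence $W<0$ if
the approximation is good enough. On $\{|q|\ge3R\}$, $P$ is bounded away
from $0$, so $W\le-|q|^2$ for large $\nu$.
\qed

We can now answer the questions of the Introduction.

\begin{theorem}
  \label{thm-main}
  Let $V_0$ be any smooth well and let $R,\eta>0$. There is a polynomial
  well $V$, tending to $+\infty$ at infinity, such that $|V-V_0|<\eta$
  on $\{|q|\le R\}$ and the flow of $\frac12|p|^2+V(q)$ on the energy
  surface $\{H=0\}$ is ergodic, with nonzero Lyapunov exponents almost
  everywhere. In particular, this flow has positive metric entropy.
\end{theorem}

\proof Enlarge $R$ so that $\{V_0\le0\}\subset\{|q|<R\}$. Approximate
$V_0$ by a polynomial in $C^1(\{|q|\le3R\})$ and add
$(|q|^2/4R^2)^\nu$, with $\nu$ large. The result is a polynomial well
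that tends to $+\infty$, is close to $V_0$ on $\{|q|\le R\}$, and has
its Hill region in $\{|q|<R\}$. So we may assume that $V_0$ is as in
Section \ref{sec-hyp}. Take $W_1$ from Proposition \ref{prop-W1}, with
$\sup|W_1-W_0|<\eta$. By Proposition \ref{prop-poly}, there is a
compatible polynomial $W$ that is within $\eta$ of $W_1$ on
$\{|q|\le R\}$ and so close to $W_1$ that Theorem \ref{thm-hyp} applies.
Then $V:=-W/2$ has all the required properties.
\qed

\begin{remark}
  The Hill region of $V$ is diffeomorphic to that of $V_0$. Taking
  $V_0=|q|^2-1$ gives polynomial potentials, arbitrarily close to the
  harmonic oscillator on any given disc, with an ergodic energy surface
  diffeomorphic to $S^3$. The neutral curves do not in general persist
  when the energy is changed, and the theorem asserts nothing about the
  neighboring levels.
\end{remark}

\begin{thebibliography}{LLUZ}
\footnotesize

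\bibitem[BD]{bd} \article{K.~Burns and V.~J.~Donnay}{Embedded surfaces
  with ergodic geodesic flow}{Internat.\ J.\ Bifur.\ Chaos \textbf{7}
  (1997), 1509--1527}

\bibitem[BGR]{bgr} \article{K.~Burns, T.~Gedeon and Y.~Ruan}{A smooth
  Riemannian metric on an arbitrary product of spheres with Bernoulli
  geodesic flow}{arXiv:2610.30464}

\bibitem[BG]{bg} \article{K.~Burns and M.~Gerber}{Real analytic
  Bernoulli geodesic flows on $S^2$}{Ergodic Theory Dynam.\ Systems
  \textbf{9} (1989), 27--45}

\bibitem[BL]{bl} \article{L.~Bussolari and M.~Lenci}{Hyperbolic
  billiards with nearly flat focusing boundaries.~I}{arXiv:0712.3802}

\bibitem[DR]{dr} \article{P.~Dahlqvist and G.~Russberg}{Existence of
  stable orbits in the $x^2y^2$ potential}{Phys.\ Rev.\ Lett.\
  \textbf{65} (1990), 2837--2838}

\bibitem[D]{d} \article{V.~J.~Donnay}{Geodesic flow on the two-sphere.
  I.~Positive measure entropy; II.~Ergodicity}{Ergodic Theory Dynam.\
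  Systems \textbf{8} (1988), 531--553; Lecture Notes in Math.\
  \textbf{1342}, Springer, 1988, 112--153}

\bibitem[DL]{dl} \article{V.~J.~Donnay and C.~Liverani}{Potentials on
  the two-torus for which the Hamiltonian flow is ergodic}{Comm.\ Math.\
  Phys.\ \textbf{135} (1991), 267--302}

\bibitem[DP]{dp} \article{V.~J.~Donnay and C.~Pugh}{Finite horizon
  Riemannian structures and ergodicity}{Ergodic Theory Dynam.\ Systems
  \textbf{24} (2004), 89--106}

\bibitem[FH]{fh} \article{W.~Fan and B.~Hasselblatt}{Strictly convex
  ergodic billiards}{arXiv:2610.28247}

\bibitem[HMR]{hmr} \article{B.~Helffer, A.~Martinez and
  D.~Robert}{Ergodicit\'e et limite semi-classique}{Comm.\ Math.\ Phys.\
  \textbf{109} (1987), 313--326}

\bibitem[HH]{hh} \article{M.~H\'enon and C.~Heiles}{The applicability of
  the third integral of motion: some numerical experiments}{Astronom.\
  J.\ \textbf{69} (1964), 73--79}

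\bibitem[KB]{kb} \article{A.~Katok, with the collaboration of
  K.~Burns}{Infinitesimal Lyapunov functions, invariant cone families
  and stochastic properties of smooth dynamical systems}{Ergodic Theory
  Dynam.\ Systems \textbf{14} (1994), 757--785}

\bibitem[Kn]{kn} \article{A.~Knauf}{Ergodic and topological properties
  of Coulombic periodic potentials}{Comm.\ Math.\ Phys.\ \textbf{110}
  (1987), 89--112}

\bibitem[LLUZ]{lluz} \article{F.~Liu, X.~Liu, R.~Ures and
  Y.~Zhang}{Positive Liouville entropy near the round
  two-sphere}{arXiv:2612.10547}

\bibitem[MM]{mm} \article{L.~Markus and K.~R.~Meyer}{Generic Hamiltonian
  dynamical systems are neither integrable nor ergodic}{Mem.\ Amer.\
  Math.\ Soc.\ \textbf{144} (1974)}

\bibitem[TR]{tr} \article{D.~Turaev and V.~Rom-Kedar}{Elliptic islands
  appearing in near-ergodic flows}{Nonlinearity \textbf{11} (1998),
  575--600}

\bibitem[W]{w} \article{M.~Wojtkowski}{Invariant families of cones and
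  Lyapunov exponents}{Ergodic Theory Dynam.\ Systems \textbf{5} (1985),
  145--161}

\end{thebibliography}

\end{document}
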